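\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\CA}{$C^*$-algebra}
\newcommand{\SCA}{$C^*$-subalgebra}
\newcommand{\Her}{\mathrm{Her}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\Ped}{\mathrm{Ped}}
\newcommand{\sr}{\mathrm{sr}}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dt}{\delta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wtd}{\widetilde}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\ #3&#4\end{pmatrix}}

\title{Weak cancellation and stable rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

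\begin{document}
\maketitle

\begin{abstract}
We prove that a \CA\ has stable rank one if and only if its Cuntz semigroup has weak cancellation and the index maps of all its ideals vanish. Weak cancellation may be replaced by almost stable rank one. It follows from the same argument that every simple \CA\ with strict comparison by 2-quasitraces is purely infinite or has stable rank one. We also compute the stable rank of every pure \CA, and show that the stable rank of a unital simple \CA\ is determined by its Cuntz semigroup and the class of the unit.
\end{abstract}

\section{Introduction}

Stable rank for \CA s was introduced by Rieffel in \cite{Rie}, and its lowest value has been tied to cancellation from the start. For algebras of real rank zero, stable rank one is equivalent to cancellation of projections (see \cite{BH}). This equivalence fails for general simple \CA s (\cite{Tcanc}). R\o rdam and Winter showed in \cite{RW} that stable rank one forces a stronger property, weak cancellation of the Cuntz semigroup.

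In the other direction, stable rank one has been derived for simple \CA s from a series of regularity conditions. R\o rdam obtained it for unital finite ${\cal Z}$-stable algebras (\cite{R04}), and Robert obtained almost stable rank one in the stably projectionless case (\cite{RobZ}). Fu, Li and Lin proved in \cite{FLL} that a separable simple tracially approximately divisible \CA\ has strict comparison and is purely infinite or has stable rank one. Lin extended this dichotomy to separable simple pure \CA s (\cite{Lin}). Recently Thiel showed that strict comparison \emph{by traces}, together with the Global Glimm Property, implies pureness (\cite{Th26}). Thus Lin's theorem applies to separable simple algebras with strict comparison whose 2-quasitraces are traces. Thiel's argument uses additivity of traces, and a 2-quasitrace which is not a trace has been announced in \cite{OAI}. All these criteria for stable rank one require simplicity, and none is necessary, since there are simple algebras of stable rank one without strict comparison.

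In this paper we give a necessary and sufficient condition. For an arbitrary \CA\ $A$ we show (see Theorem \ref{Tmain}) that
\[
\sr(A)=1\iff
\begin{cases}
\Cu(A)\text{ has weak cancellation, and}\\
K_0(I)\to K_0(A)\text{ is injective for every ideal }I\subset A.
\end{cases}
\]
No simplicity, separability, exactness or divisibility is assumed. The first condition on the right may be replaced by almost stable rank one. So for simple \CA s, stable rank one, almost stable rank one and weak cancellation are the same property (see Corollary \ref{Csimple}). The first two were known to agree in the presence of strict comparison and realization of all ranks (\cite{FL}).

If $A$ has strict comparison, or only $m$-comparison for some $m$, then weak cancellation may be replaced by the absence of non-zero properly infinite projections in the quotients of $A$ (see Theorem \ref{Tcomp}). This covers all ${\cal Z}$-stable algebras and all algebras of finite nuclear dimension. In particular, every simple \CA\ with strict comparison is purely infinite or has stable rank one (see Corollary \ref{Cdich}). This contains the dichotomies mentioned above, and it removes the assumption on traces from Thiel's pureness theorem for separable simple algebras.

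The method also reaches the higher values of the stable rank. For a unital simple \CA\ $A$, we show that $\sr(A)-1$ is the least number of copies of the unit which must be given up in order to cancel in $\Cu(A)$ (see Theorem \ref{Trho}). In the stably finite case we obtain the bound $\sr(A)\le\lceil\rc(A)\rceil+1$ in terms of the radius of comparison, and Villadsen's algebras show that it is sharp. Finally, the stable rank of a pure \CA\ is $1$, $2$ or $\infty$, and we determine when each value occurs (see Theorem \ref{Tpure}).

The proofs in \cite{R04} and \cite{FLL} approximate elements by products of nilpotents. We work instead with Bass's form of the stable rank, as in \cite{HV}. The approximation problem is first solved after stabilizing by finitely many copies of one small positive element; this is where $K$-theory enters. The copies are then removed one at a time by an explicit formula (Lemma \ref{Lformula}). Cancelling small summands one by one is an old idea for projections and projective modules (cf.\ \cite{War}). The point here is that the summands need not be projections, and that no error accumulates, however many of them there are.

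Section 2 collects notation and known facts. Section 3 contains the reduction procedure, and Section 4 verifies its hypothesis. Stable rank one is characterized in Section 5, and higher stable ranks are treated in Section 6. Section 7 gives examples.

\section{Preliminary}

\begin{nota}
Let $A$ be a \CA. Ideals are closed and two-sided unless they are called left ideals. We write $\wtd A$ for $A$ with a new unit adjoined, even if $A$ is unital, $\Ped(A)$ for the Pedersen ideal, and $\Her(a)=\overline{aAa}$ for $a\in A_+$. The function $f_\ep$ is $0$ on $[0,\ep/2]$, is $1$ on $[\ep,\infty)$, and is linear in between.
\end{nota}

\begin{df}
A rectangular matrix $x$ over a unital \CA\ is left invertible if $yx=1$ for some matrix $y$, or equivalently if $x^*x$ is invertible. This is an open condition. The stable rank $\sr(A)$ is the least $n$ such that the left invertible columns are dense in $M_{n,1}(\wtd A)$. If $A$ is unital, one may use $A$ in place of $\wtd A$. One has $\sr(A)=1$ if and only if $GL(\wtd A)$ is dense in $\wtd A$. Stable rank one passes to quotients, matrix algebras and hereditary \SCA s (\cite{Rie}, \cite{BP}).

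We say that $A$ has almost stable rank one if $B\subset\overline{GL(\wtd B)}$ for every hereditary \SCA\ $B\subset A$ (\cite{RobZ}).
\end{df}

\begin{nota}
We write $\lesssim$ for Cuntz subequivalence, $\la a\ra\in\Cu(A)$ for the class of $a\in(A\otimes{\cal K})_+$, and $\ll$ for compact containment. We use the elementary properties of these relations freely (see \cite{R92}, \cite{CEI}), together with the following facts.
\begin{itemize}
\item[(F1)] $\xi\ll\la a\ra$ if and only if $\xi\le\la(a-\ep)_+\ra$ for some $\ep>0$. Every class is the supremum of a $\ll$-increasing sequence of classes of matrices over $A$.
\item[(F2)] If $a,b\in A_+$, $a\lesssim b$, and $f\ge0$ is continuous and vanishes near $0$, then there is $j\in A$ with $j^*j=f(a)$ and $jj^*\in\Her(b)$ (\cite[Proposition 2.4]{R92}).
\item[(F3)] Let $\pi:A\to A/I$ be a quotient map. Then $\pi(a)\lesssim\pi(b)$ if and only if $\la a\ra\le\la b\ra+\la c\ra$ for some $c\in(I\otimes{\cal K})_+$ (\cite{CRS}).
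\item[(F4)] If $B\ne0$ has no non-zero commutative hereditary \SCA, then for every $k$ it contains $k$ non-zero, mutually orthogonal, mutually Cuntz equivalent positive elements. This follows by iterating Kaplansky's observation that a noncommutative \CA\ contains a non-zero element of square zero.
\end{itemize}
\end{nota}

\begin{df}
$\Cu(A)$ has \emph{weak cancellation} if
\[
\xi+\zeta\le\eta+\zeta'\ \text{ and }\ \zeta'\ll\zeta\quad\text{imply}\quad\xi\le\eta .
\]
Equivalently, $\xi+\zeta\ll\eta+\zeta$ implies $\xi\ll\eta$ (\cite[Lemma 2.5]{APRT}). This holds if $\sr(A)=1$ (\cite[Theorem 4.3]{RW}).

Write $\xi<_s\eta$ if $(k+1)\xi\le k\eta$ for some $k\ge1$. We say that $A$ has \emph{$m$-comparison} if $\xi\le\eta_0+\dots+\eta_m$ whenever $\xi<_s\eta_i$ for $0\le i\le m$ (\cite{Win}). The case $m=0$ is almost unperforation, which is equivalent to strict comparison by 2-quasitraces (\cite[Proposition 6.2]{ERS}). We call it \emph{strict comparison}. A \CA\ is \emph{pure} if its Cuntz semigroup is almost unperforated and almost divisible.
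\end{df}

\begin{df}
We say that $A$ has \emph{vanishing index maps} if the index map $K_1(A/I)\to K_0(I)$ is zero for every ideal $I$. By exactness, this means that each $K_0(I)\to K_0(A)$ is injective, or equivalently that each $K_1(A)\to K_1(A/I)$ is surjective.
\end{df}

\begin{lem}\label{Lindex}
Suppose that $A$ has vanishing index maps.
\begin{enumerate}
\item[\rm(1)] Every quotient of $A$ has vanishing index maps, and $K_0(B)\to K_0(A)$ is injective for every hereditary \SCA\ $B$.
\item[\rm(2)] If $J$ is an ideal of $A$ and $x\in\wtd A$ is invertible modulo $J$, then for some $m$ there is $W\in GL_m(\wtd A)$ with $W-(x\oplus1_{m-1})\in M_m(J)$.
\item[\rm(3)] Every commutative hereditary \SCA\ of $A$ has stable rank one.
\item[\rm(4)] If $A$ has no non-zero properly infinite projection, then every left invertible element of $\wtd A$ is invertible.
\end{enumerate}
\end{lem}

\begin{proof}
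(1) For ideals $I\subset J$, the surjection $K_1(A)\to K_1(A/J)$ factors through $K_1(A/I)$. This gives the first claim. The second holds because $B$ has the same $K_0$-group as the ideal it generates (\cite{Ex}).

(2) The $K_1$-class of the image of $x$ lifts. So, for large $m$, the image of $x\oplus1_{m-1}$ is the product of a liftable invertible and an element of the identity component of $GL_m(\wtd A/J)$. The latter also lifts to an invertible.

(3) Let $C$ be such a subalgebra. Its ideals are hereditary in $A$, so $C$ has vanishing index maps by (1). Write $\wtd C=C(X)$, with $\infty\in X$ the added point. Let $x\in C(X)$ and $0<\ep<|x(\infty)|$, and put $Y=\{t:|x(t)|\ge\ep\}$. Applying (2) and taking the determinant, we get an invertible $u\in C(X)$ with $u=x$ on $Y$. As $\dt\to0^+$, the invertibles $u(f_{2\ep}(|x|)+\dt)$ converge to $xf_{2\ep}(|x|)$, which is within $2\ep$ of $x$. The elements with $x(\infty)\ne0$ are dense, so $\sr(C)=1$.

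(4) Let $s\in\wtd A$ be an isometry and $p=1-ss^*\in A$. Then $[p]=0$ in $K_0(A)$, hence in $K_0(pAp)$ by (1). So $p\otimes1_{n+1}$ is equivalent to $p\otimes1_n$ for some $n\ge1$, and therefore $p\otimes1_{2n}$ is equivalent to $p\otimes1_n$. But $p\otimes 1_n$ is equivalent to $1-s^ns^{*n}\in A$. Hence $p=0$. The claim follows by polar decomposition.
\end{proof}

\section{Dilations and left invertible elements}

Throughout this section $D$ is a unital \CA. If $L$ is a closed left ideal of $D$, then $L\cap L^*$ is a hereditary \SCA, and it is non-zero when $L$ is.

\begin{df}\label{Droom}
Let $B$ be a \CA\ and $h\in B_+$. We say that $B$ \emph{has room for} $h$ if, for every $w\in B_+$ with $w\lesssim h\oplus h$ and every $\ep>0$, there is a contraction $j\in B$ such that
\[
\|wj\|<\ep\quad\text{and}\quad\|j^*jh-h\|<\ep .
\]
\end{df}

The following formula removes the last row and column of a left invertible matrix.

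\begin{lem}\label{Lformula}
For every $M\ge1$ there is $\dt>0$ with the following property. Let
\[
V=\mat abcd,\qquad W=\mat{a'}{b'}{c'}{d'}
\]
be elements of $M_{N+1}(D)$ with $a,a'\in M_N(D)$, $\|V\|,\|W\|\le M$ and $WV=1$. Let $v\in M_{N,1}(D)$ be a contraction such that
\begin{equation}\label{small}
cv,\qquad v^*b',\qquad(1-v^*v)c,\qquad(1-v^*v)(d-1)
\end{equation}
all have norm less than $\dt$. Then
\begin{equation}\label{formula}
T=a+bv^*+av\bigl(c+(d-1)v^*\bigr)
\end{equation}
is left invertible in $M_N(D)$.
\end{lem}

\begin{proof}
Write $\approx$ for equality up to an error of norm at most $K\dt$, where $K$ depends only on $M$. Put $t=c+(d-1)v^*$ and $s=t+v^*=c+dv^*$. The equation $WV=1$ says that
\[
a'a=1-b'c,\qquad a'b=-b'd,\qquad c'a=-d'c,\qquad c'b=1-d'd .
\]
Since $T=a+bv^*+avt$ and $cv\approx0$, we obtain
\begin{align*}
a'T&=1-b's+(1-b'c)vt\approx1-b's+vt,\\
c'T&=v^*-d's-d'cvt\approx v^*-d's .
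\end{align*}
Since $v^*b'\approx0$ and $v^*vt\approx t$, the first line gives $v^*a'T\approx v^*+t=s$. Put $S=a'+vc'+\bigl(b'+v(d'-1)\bigr)v^*a'$. Then
\begin{align*}
ST&\approx(1-b's+vt)+v(v^*-d's)+\bigl(b'+v(d'-1)\bigr)s\\
&=1+v(t+v^*-s)=1 .
\end{align*}
So $ST$ is invertible if $\dt$ is small enough.
\end{proof}

\begin{df}\label{Ddil}
Fix a closed left ideal $L\subset D$ and $h\in(L\cap L^*)_+$. For $N\ge0$ put
\[
H_N=\Her(1\oplus h\oplus\dots\oplus h)\subset M_{N+1}(D),
\]
with rows and columns numbered $0,\dots,N$. Thus a matrix belongs to $H_N$ exactly when the entries of its rows $1,\dots,N$ lie in $\overline{hD}$ and the entries of its columns $1,\dots,N$ lie in $\overline{Dh}$.

An \emph{$N$-dilation} of $x\in D$ is a left invertible $V\in1+H_N$ such that $V_{00}\in x+L$ and $V_{i0}\in L$ for $i\ge1$. In particular, a $0$-dilation is a left invertible element of $x+L$.
\end{df}

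\begin{lem}\label{Lstep}
Suppose that $B=L\cap L^*$ has room for $h$. If $x$ has an $N$-dilation with $N\ge1$, then it has an $(N-1)$-dilation.
\end{lem}

\begin{proof}
Let $V$ be an $N$-dilation, and let $W=(V^*V)^{-1}V^*\in1+H_N$. Write $V$ and $W$ in blocks as in Lemma \ref{Lformula}. The $0$-th entries of $c$ and $b'$ satisfy $c_0\in L\cap\overline{hD}$ and $b_0'\in\overline{Dh}$. Put $e_0=(1,0,\dots,0)^{T}\in M_{N,1}(D)$.

We first move $b_0'$ close to $L^*$. For a positive contraction $g\in B$, set
\[
\sigma=ae_0(1-g)b_0',\qquad E=\mat1\sigma01\in1+H_N .
\]
Since $c_0\in L$, the matrix $EV$ is again an $N$-dilation of $x$. It has the same last row as $V$, and $WE^{-1}$ is a left inverse of it. The norms of $EV$ and $WE^{-1}$ are bounded by some $M$ independent of $g$. Let $\dt$ be given by Lemma \ref{Lformula} for this $M$.

The upper right block of $WE^{-1}$ is $b'-a'\sigma$. Since $a'a=1-b'c$, its $0$-th entry is
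\[
b_0'-(1-b_0'c_0)(1-g)b_0'=gb_0'+b_0'c_0(1-g)b_0' .
\]
As $c_0^*c_0\in B$, we can choose $g$ so that the last term has norm less than $\dt/2$. Put $\beta=gb_0'$. Now replace $V$ and $W$ by $EV$ and $WE^{-1}$, keeping the names of the blocks. Then $c$ and $d$ are unchanged, and the $0$-th entry of $b'$ is within $\dt/2$ of $\beta$.

The element $w=c_0^*c_0+\beta\beta^*$ belongs to $B_+$. It satisfies $w\lesssim h\oplus h$, because $c_0c_0^*$ and $\beta^*\beta$ lie in $\Her(h)$. Moreover, $d-1$ and the entries of $c$ lie in $\overline{hD}$. So Definition \ref{Droom}, with $\ep$ small enough, provides a contraction $j\in B$ with
\[
\|c_0j\|<\dt,\quad\|j^*\beta\|<\dt/2,\quad\|(1-j^*j)c\|<\dt,\quad\|(1-j^*j)(d-1)\|<\dt .
\]
For $v=e_0j$, all four elements in \eqref{small} have norm less than $\dt$. Hence the matrix $T$ in \eqref{formula} is left invertible.

It remains to check the form of $T$. For $i\ge1$, both $b_i$ and $a_{i0}$ lie in $\overline{hD}$, and so does row $i$ of $T-a$. For $l\ge1$, column $l$ of $T-a$ is $avc_l$, whose entries lie in $\overline{Dh}$. Thus $T\in1+H_{N-1}$. Column $0$ of $T-a$ is $bj^*+av(c_0+(d-1)j^*)$, and its entries lie in $L$ because $j^*,c_0\in L$. So $T$ is an $(N-1)$-dilation of $x$.
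\end{proof}

\begin{rem}\label{Rau}
Let $J$ be the ideal generated by $h\in D_+$, let ${\cal F}\subset J$ be finite, and let $\ep>0$. Then there is a row $s$ with entries in $\overline{Dh}$ such that $\|ss^*z-z\|<\ep$ for all $z\in{\cal F}$. Indeed, there is a row $r$ with entries in $Dh$ such that each $z\in{\cal F}$ is close to $r$ times some column. Take $s=r\psi(r^*r)$ with $\psi(t)=(f_\dt(t)/t)^{1/2}$ and $\dt$ small, so that $ss^*=f_\dt(rr^*)$.
\end{rem}

\begin{prop}\label{Preduce}
Let $L\subset D$ be a closed left ideal, let $h\in(L\cap L^*)_+$, and let $J$ be the ideal generated by $h$. Suppose that $L\cap L^*$ has room for $h$, or that $\sr(\Her(h))=1$. Let
\[
V=\mat xbc{1+k}\in M_{1+m}(D)
\]
be left invertible, where $x\in D$, $c\in M_{m,1}(L\cap J)$ and $k\in M_m(J)$. Then $x+L$ contains a left invertible element.
\end{prop}

\begin{proof}
Taking $m$ diagonal copies of a row from Remark \ref{Rau}, we find $s\in M_{m,N}(D)$, with entries in $\overline{Dh}$, such that $ss^*c$ and $ss^*k$ are as close as we like to $c$ and $k$. Put
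\[
V_0=\mat xb{ss^*c}{1_m+ss^*k},\qquad V_1=\mat x{bs}{s^*c}{1_N+s^*ks}.
\]
We choose $s$ so that $V_0$ is left invertible. Since $V_0(1\oplus s)=(1\oplus s)V_1$, the matrix $1\oplus s$ is a left multiple of $V_1$. The identity
\[
1_{1+N}=(0\oplus1_N)V_1+\mat10{-s^*c}{-s^*k}(1\oplus s)
\]
then shows that $V_1$ is left invertible. So $V_1$ is an $N$-dilation of $x$.

If $L\cap L^*$ has room for $h$, apply Lemma \ref{Lstep} $N$ times. If $\sr(\Her(h))=1$, then $M_N(\Her(h))$ has stable rank one. We may therefore perturb the lower right block of $V_1$ to an invertible $d_1$, keeping the matrix left invertible. By row and column operations, $x-bs\,d_1^{-1}s^*c\in x+L$ is left invertible.
\end{proof}

Our dilations will come from a variant of Whitehead's matrix. For $X\in M_{n,m}(D)$ and $Y\in M_{m,n}(D)$, put
\begin{equation}\label{omega}
\Omega(X,Y)=\mat X{XY-1_n}{1_m-YX}{2Y-YXY}.
\end{equation}
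This is invertible in $M_{n+m}(D)$, because
\[
\Omega(X,Y)=\mat{1_n}0{-Y}{1_m}\mat{1_n}X0{1_m}\mat0{-1_n}{1_m}Y .
\]

The next lemma is the argument of Herman and Vaserstein (\cite{HV}).

\begin{lem}\label{LHV}
Let $x\in M_{n,1}(D)$, $\ep>0$ and $L=\overline{D(\ep-|x|)_+}$. Then $1-yx\in L$ for some $y\in M_{1,n}(D)$. If $x+M_{n,1}(L)$ contains a left invertible column, then the distance from $x$ to the left invertible columns is at most $2\ep$.
\end{lem}

\begin{proof}
Take $y=\max(|x|,\ep)^{-2}x^*$. Let $x'\in x+M_{n,1}(L)$ be left invertible. Since $Lf_{2\ep}(|x|)=0$, the left invertible columns $x'(f_{2\ep}(|x|)+\dt)$ converge to $xf_{2\ep}(|x|)$ as $\dt\to0^+$. This limit is within $2\ep$ of $x$.
\end{proof}

\begin{lem}\label{Lmin}
Let $A$ be a \CA\ with $\sr(A)>n$. Then there are a quotient $A_1$ of $A$, a non-zero closed left ideal $L$ of $\wtd A_1$ contained in $A_1$, and $x\in M_{n,1}(\wtd A_1)$ such that
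\begin{enumerate}
\item[\rm(i)] no element of $x+M_{n,1}(L)$ is left invertible, and
\item[\rm(ii)] for every non-zero ideal $J$ of $A_1$, there are $x'\in x+M_{n,1}(L)$ and $y'\in M_{1,n}(\wtd A_1)$ with $1-y'x'\in L\cap J$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $x\in M_{n,1}(\wtd A)$ which has non-zero scalar part and positive distance from the left invertible columns. For small $\ep$, Lemma \ref{LHV} gives a closed left ideal $L_0\subset A$ and a row $y$ such that $1-yx\in L_0$ and $x+M_{n,1}(L_0)$ has no left invertible element.

Consider the ideals $I$ of $A$ such that no element of $x+M_{n,1}(L_0)$ is left invertible modulo $I$. A column which is left invertible modulo the closed union of a chain of ideals is left invertible modulo one of them. So Zorn's lemma gives a maximal such $I$. Let $A_1=A/I$, let $L$ be the closure of the image of $L_0$, and keep the names $x,y$ for their images. Then (i) holds, since left invertibility is an open condition. Also $L\ne0$, since $0\ne1-yx\in L$.

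Let $J\ne0$ be an ideal of $A_1$. By maximality there are $x'\in x+M_{n,1}(L)$ and $y_1$ with $1-y_1x'\in J$. We still have $1-yx'\in L$. The product $(1-y_1x')(1-yx')$ lies in $L\cap J$ and has the form $1-y'x'$.
\end{proof}

\section{Room and the Cuntz semigroup}

\begin{lem}\label{Lann}
Let $B$ be a \CA, $e,w\in B_+$ and $\ep>0$. There is $y\in\Her(e)_+$ such that
\[
\la e\ra\le\la y\ra+\la(w-\ep)_+\ra
\]
and $\|w^{1/2}j\|^2\le2\ep$ for every contraction $j\in\overline{yB}$.
\end{lem}

\begin{proof}
Put $t=e^{1/2}(2\ep-w)e^{1/2}$, $z=e^{1/2}t_+^{1/2}$ and $y=zz^*$. Then $z^*(2\ep-w)z=t_+^2\ge0$. Hence $j^*wj\le2\ep j^*j$ for all $j\in\overline{zB}=\overline{yB}$. Also $t_+^2\le2\ep z^*z$, so $t_+\lesssim y$. Finally, $w\le\ep+(w-\ep)_+$ gives
\[
\ep e\le t_++e^{1/2}(w-\ep)_+e^{1/2},
\]
and the inequality in the Cuntz semigroup follows.
\end{proof}

\begin{lem}\label{Lcrit}
Let $h\in B_+$, and let $e_0,\dots,e_m\in B_+$ be mutually orthogonal. Suppose that $\la h\ra\le\sum_i\la y_i\ra$ whenever $y_i\in\Her(e_i)_+$ and $\zeta\ll2\la h\ra$ satisfy $\la e_i\ra\le\la y_i\ra+\zeta$ for all $i$. Then $B$ has room for $h$.
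\end{lem}

\begin{proof}
Let $w\in B_+$ with $w\lesssim h\oplus h$, and let $\ep>0$. Apply Lemma \ref{Lann} to each $e_i$ to obtain $y_i$. Since $\la(w-\ep)_+\ra\ll2\la h\ra$, we have $h\lesssim y:=\sum_iy_i$. By (F2), there is $j\in\overline{yB}$ with $j^*j=f_\ep(h)$. The $y_i$ are orthogonal, so $j$ is the sum of the contractions $j_i=\lim_ny_i^{1/n}j\in\overline{y_iB}$. Thus $\|w^{1/2}j\|\le(m+1)\sqrt{2\ep}$ and $\|j^*jh-h\|\le\ep$. Since $\ep$ is arbitrary, the lemma follows.
\end{proof}

\begin{df}
A \CA\ $A$ has \emph{property} (R) if there is an integer $k\ge1$ such that the following holds. If $B$ is a hereditary \SCA\ of a quotient of $A$, and $h_1,\dots,h_k\in B_+$ are mutually orthogonal and mutually Cuntz equivalent, then $B$ has room for $h_1$.
\end{df}

\begin{rem}\label{RR}
Property (R) passes to quotients. It also excludes non-zero properly infinite projections from all quotients. Indeed, if $p$ were one, we could take the corner cut by $p$ as $B$, take orthogonal subprojections equivalent to $p$ as the $h_i$, and take $w=p$. Then $\|wj\|=\|j\|$ for $j\in B$, so $B$ has no room for $h_1$.
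\end{rem}

The following is the scaling element argument of Blackadar and Cuntz (\cite{BC}).

\begin{lem}\label{Lscale}
If $a\in A_+\setminus\{0\}$ and $2\la a\ra\ll\la a\ra$, then $A$ contains a non-zero properly infinite projection.
\end{lem}

\begin{proof}
Choose $\dt>0$ with $a\oplus a\lesssim(a-\dt)_+$, and put $f=f_\dt(a)$. By (F2), there are $x_1,x_2\in\Her(a)$ with $x_i^*x_i=f$, $x_1^*x_2=0$ and $fx_i=x_i$. Then $s=x_1+(1-f)^{1/2}$ is an isometry in $\wtd A$, and $s^*x_2=0$. The projection $p=1-ss^*$ lies in $\Her(a)$, and $f=x_2^*px_2$. Therefore $2\la p\ra\le2\la a\ra\le\la f\ra\le\la p\ra$. In particular $p\neq0$.
\end{proof}

\begin{prop}\label{PR}
Each of the following conditions implies that $A$ has property {\rm(R)}.
\begin{enumerate}
\item[\rm(a)] $\Cu(A)$ has weak cancellation.
\item[\rm(b)] $A$ has almost stable rank one.
\item[\rm(c)] $A$ has $m$-comparison for some $m$, and no quotient of $A$ contains a non-zero properly infinite projection.
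\end{enumerate}
\end{prop}

\begin{proof}
All three conditions pass to quotients. For (b), take preimages of hereditary \SCA s. For weak cancellation and $m$-comparison, use (F1) and (F3) to lift the given inequalities to $\Cu(A)$, adding a class from the ideal to $\eta$ or to the $\eta_i$. So we may assume that $B$ is a hereditary \SCA\ of $A$ itself. Write $h=h_1$.

(a) Take $k=3$ and $e_0=h_1+h_2+h_3$. If $\la h\ra+2\la h\ra\le\la y\ra+\zeta$ with $\zeta\ll2\la h\ra$, then $\la h\ra\le\la y\ra$. So Lemma \ref{Lcrit} applies.

(b) Take $k=3$. Let $w\in B_+$ with $w\lesssim h\oplus h$, and let $\ep>0$. By (F2), there are $z,j_0\in B$ with
\[
z^*z=(w-\ep)_+,\quad zz^*\in\Her(h_1+h_2),\quad j_0^*j_0=f_\ep(h),\quad j_0j_0^*\in\Her(h_3).
\]
In particular $z^*j_0=0$. Since $z$ is a limit of invertibles of $\wtd B$, polar decomposition gives unitaries $u_n\in\wtd B$ with $u_n|z|\to z$. Then $|z|u_n^*j_0\to z^*j_0=0$. For large $n$, the contraction $j=u_n^*j_0\in B$ satisfies $\|wj\|<2\ep$ and $j^*j=f_\ep(h)$.

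(c) Take $k=4(m+1)$, and group the $h_l$ in fours to obtain $e_0,\dots,e_m$. By Lemma \ref{Lcrit} and $m$-comparison, it suffices to show that
\begin{equation}\label{four}
4\la h\ra\le\la y\ra+\zeta,\qquad\zeta\ll2\la h\ra
\end{equation}
implies $\la h\ra<_s\la y\ra$ for $y\in B_+$.

In the quotient by the ideal generated by $y$, the image $a$ of $h_1+h_2$ satisfies $2\la a\ra\ll\la a\ra$. By Lemma \ref{Lscale}, $a=0$. So $h$ lies in the ideal generated by $y$, and hence $\zeta\le N\la y\ra$ for some $N\ge1$. From \eqref{four} we also have $4\la h\ra\le\la y\ra+2\la h\ra$, and induction gives
\[
(2r+2)\la h\ra\le r\la y\ra+\zeta\qquad(r\ge1).
\]
Taking $r=N$, we get $(2N+2)\la h\ra\le2N\la y\ra$.
\end{proof}

\section{Stable rank one}

\begin{thm}\label{Tmain}
For every \CA\ $A$, the following are equivalent.
\begin{enumerate}
\item[\rm(1)] $A$ has stable rank one.
\item[\rm(2)] $\Cu(A)$ has weak cancellation, and $A$ has vanishing index maps.
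\item[\rm(3)] $A$ has almost stable rank one and vanishing index maps.
\item[\rm(4)] $A$ has property {\rm(R)} and vanishing index maps.
\end{enumerate}
\end{thm}

\begin{proof}
Assume (1). Any lift of an invertible matrix over $\wtd A/I$ can be perturbed to an invertible matrix over $\wtd A$. A small perturbation does not change the $K_1$-class of the image, so the index maps vanish. Now (2) follows from \cite[Theorem 4.3]{RW}, and (3) holds because stable rank one passes to hereditary \SCA s. Each of (2) and (3) implies (4) by Proposition \ref{PR}.

Assume (4), and suppose that $\sr(A)>1$. Let $A_1$, $L$ and $x$ be as in Lemma \ref{Lmin} with $n=1$. Then $A_1$ satisfies (4). Put $D=\wtd A_1$ and $B=L\cap L^*\ne0$.

We choose a non-zero $h\in B_+$ as follows. If $B$ has a non-zero commutative hereditary \SCA, take $h$ in it. Then $\sr(\Her(h))=1$ by Lemma \ref{Lindex}(3). Otherwise, (F4) and property (R) give a non-zero $h$ for which $B$ has room. In either case $h$ satisfies the hypothesis of Proposition \ref{Preduce}.

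Let $J$ be the ideal generated by $h$. After changing $x$ within $x+L$, Lemma \ref{Lmin}(ii) gives $y\in D$ with
\[
\lambda:=1-yx\in L\cap J .
\]
By Remark \ref{RR} and Lemma \ref{Lindex}(4), applied to $A_1/J$, the element $y$ is a two-sided inverse of $x$ modulo $J$. By Lemma \ref{Lindex}(2), there is $W\in GL_m(D)$ congruent to $X=x\oplus1_{m-1}$ modulo $J$. Put $Y=y\oplus1_{m-1}$ and
\[
V=(1_m\oplus W)\,\Omega(X,Y)\in GL_{2m}(D).
\]
By \eqref{omega}, $V$ is congruent modulo $J$ to $X\oplus WY$, hence to $x\oplus1_{2m-1}$. The first column of $V$ consists of $x$, then $m-1$ zeros, and then the column $W(\lambda,0,\dots,0)^T$, whose entries lie in $L\cap J$. By Proposition \ref{Preduce}, $x+L$ contains a left invertible element. This contradicts Lemma \ref{Lmin}(i).
\end{proof}

A simple \CA\ trivially has vanishing index maps, so we obtain the following.

\begin{cor}\label{Csimple}
For a simple \CA\ $A$, the following are equivalent: $A$ has stable rank one; $A$ has almost stable rank one; $\Cu(A)$ has weak cancellation.
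\end{cor}

\begin{thm}\label{Tcomp}
Let $A$ be a \CA\ with $m$-comparison for some $m\ge0$. Then $A$ has stable rank one if and only if $A$ has vanishing index maps and no quotient of $A$ contains a non-zero properly infinite projection.
\end{thm}

\begin{proof}
Combine Theorem \ref{Tmain} with Proposition \ref{PR}(c) and Remark \ref{RR}.
\end{proof}

\begin{cor}\label{Cdich}
Let $A$ be a simple \CA\ with strict comparison, or more generally with $m$-comparison for some $m$. Then $A$ is purely infinite or has stable rank one. Moreover, every separable non-elementary simple \CA\ with strict comparison is pure.
\end{cor}

\begin{proof}
If $\sr(A)>1$, then $A$ contains a non-zero properly infinite projection $p$ by Theorem \ref{Tcomp}. In particular $A$ is non-elementary. Let $a,b\in A_+\setminus\{0\}$, and choose non-zero orthogonal $b_0,\dots,b_m\in\Her(b)_+$. By simplicity, $(N+1)\la p\ra\le\la p\ra\le N\la b_i\ra$ for large $N$. Hence $p\lesssim b$. Also each $\la(a-\ep)_+\ra$ is below a multiple of $\la p\ra$, so $a\lesssim p$. Thus $a\lesssim b$, and $A$ is purely infinite.

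Purely infinite simple algebras are pure. A separable non-elementary simple \CA\ of stable rank one realizes all ranks, by \cite{Th20} and \cite[Theorem 7.14]{APRT}. If it also has strict comparison, it is therefore pure (see \cite[Corollary 1.2 and Section 2]{Lin}).
\end{proof}

\section{Higher stable rank}

\begin{df}
For a unital \CA\ $A$, let $\rho(A)$ be the least integer $r\ge0$ such that, in $\Cu(A)$,
\begin{equation}\label{rho}
\xi+\zeta+r\la1\ra\le\eta+\zeta'\ \text{ and }\ \zeta'\ll\zeta\quad\text{imply}\quad\xi\le\eta .
\end{equation}
If there is no such $r$, put $\rho(A)=\infty$. Thus $\rho(A)=0$ means weak cancellation.

If $A$ is also simple and stably finite, its radius of comparison $\rc(A)$ is the infimum of those $r>0$ such that $a\lesssim b$ for all positive matrices $a,b$ over $A$ satisfying $d_\tau(a)+r<d_\tau(b)$ for every normalized 2-quasitrace $\tau$ (\cite{Tflat}).
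\end{df}

The first lemma is a Cuntz semigroup version of Warfield's cancellation theorem (\cite{War}). The reduction to multiples of the unit follows \cite{RW}.

\begin{lem}\label{Llower}
If $A$ is unital and $\sr(A)\le r+1$, then \eqref{rho} holds.
\end{lem}

\begin{proof}
We first recall that the left invertible matrices are dense in $M_{N+r,N}(A)$ for all $N$. For $N=1$ this is the hypothesis. For $N\ge2$, perturb the first column to be left invertible. Since $N+r\ge\sr(A)+1$, an element of $GL_{N+r}(A)$ carries it to $(1,0,\dots,0)^T$ (\cite[Corollary 4.10]{Rie}). Then perturb the lower right block by induction.

Assume the hypothesis of \eqref{rho}. Choose $c\in M_N(A)_+$ and $\dt>0$ with $\zeta'\le\la(c-\dt)_+\ra$ and $\la c\ra\le\zeta$. For $c'=(\dt-c)_+$ we have $\zeta'+\la c'\ra\le N\la1\ra\le\zeta+\la c'\ra$. Hence
\[
\xi+(N+r)\la1\ra\le\eta+N\la1\ra .
\]
Let $a\in M_p(A)_+$ satisfy $\la a\ra\ll\xi$, and let $0<\ep<1$. By (F1), it is enough to show that $\la(a-\ep)_+\ra\le\eta$. There is $b\in M_q(A)_+$ with $\la b\ra\le\eta$ and $a\oplus1_{N+r}\lesssim b\oplus1_N$. By (F2), there is a block matrix $T=(T_{il})_{i,l=1,2}$ with
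\[
T^*T=f_\ep(a)\oplus1_{N+r},\qquad TT^*\in\Her(b\oplus1_N).
\]
Here $T_{22}\in M_{N,N+r}(A)$. Choose $S$ with a right inverse $S'$ and with $\|S-T_{22}\|<1/2$. Let $T'$ be $T$ with $T_{22}$ replaced by $S$, and put
\[
\Phi=\begin{pmatrix}1\\-S'T_{21}\end{pmatrix}(a-\ep)_+^{1/2},\qquad z=T'\Phi .
\]
Since $T^*T\Phi=\Phi$ and $\|T-T'\|<1/2$, we have $z^*z\ge\frac14\Phi^*\Phi\ge\frac14(a-\ep)_+$. The lower block of $z$ is zero, so $zz^*\in\Her(b\oplus0)$. Thus $(a-\ep)_+\lesssim b$.
\end{proof}

\begin{lem}\label{Lupper}
Let $A$ be a unital simple infinite-dimensional \CA, and let $n\ge1$. Suppose that, for $h\in A_+\setminus\{0\}$ and $y\in M_n(A)_+$,
\begin{equation}\label{upper}
4\la h\ra+(n-1)\la1\ra\le\la y\ra+\zeta\ \text{ and }\ \zeta\ll2\la h\ra\quad\text{imply}\quad h\lesssim y .
\end{equation}
Then $\sr(A)\le n$.
\end{lem}

\begin{proof}
Let $x\in M_{n,1}(A)$ and $\ep>0$. Take $L$ and a row $y_0$ with $1-y_0x\in L$ as in Lemma \ref{LHV}. It suffices to find a left invertible element of $x+M_{n,1}(L)$, and we may assume that $L\ne0$. By (F4), choose non-zero, orthogonal, Cuntz equivalent $h_1,\dots,h_4\in(L\cap L^*)_+$.

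Let $D=M_n(A)$, and let $L_n\subset D$ be the closed left ideal of matrices whose first column has entries in $L$. Then $L_n\cap L_n^*$ contains
\[
h=h_1\oplus0_{n-1}\quad\text{and}\quad e_0=(h_1+\dots+h_4)\oplus1_{n-1}.
\]
By \eqref{upper} and Lemma \ref{Lcrit}, it has room for $h$. The ideal generated by $h$ is $D$.

Regard $V=\Omega(x,y_0)\oplus1_{n-1}\in GL_{2n}(A)$ as an element of $M_2(D)$. Its upper left block $X$ has first column $x$. Its lower left block has first column $(1-y_0x,0,\dots,0)^T$, and so lies in $L_n$. By Proposition \ref{Preduce}, $X+L_n$ contains a left invertible matrix. The first column of that matrix is as required.
\end{proof}

\begin{thm}\label{Trho}
Let $A$ be a unital \CA.
\begin{enumerate}
\item[\rm(1)] $\rho(A)+1\le\sr(A)\le\rho(A)+2$.
\item[\rm(2)] If $A$ is simple, then $\sr(A)=\rho(A)+1$.
\item[\rm(3)] If $A$ is simple and stably finite, then $\sr(A)\le\lceil\rc(A)\rceil+1$.
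\end{enumerate}
\end{thm}

\begin{proof}
(1) The first inequality is Lemma \ref{Llower}. For the second, let $r=\rho(A)<\infty$, $x\in M_{r+2,1}(A)$ and $\dt,\ep>0$. Lemma \ref{Lann}, with $e=1_{r+2}$ and $w=xx^*$, gives $y$ with $(r+2)\la1\ra\le\la y\ra+\la1\ra$. By \eqref{rho}, $\la1\ra\le\la y\ra$. So there is a column $j$ with $j^*j=1$ and $\|x^*j\|\le\sqrt{2\ep}$. Then
\[
(x+\dt j)^*(x+\dt j)\ge\dt^2-2\dt\sqrt{2\ep},
\]
and $x+\dt j$ is left invertible if $\ep$ is small relative to $\dt$.

Matrix algebras have stable rank one, so in (2) and (3) we may assume that $A$ is infinite-dimensional.

(2) If $\rho(A)=n-1<\infty$, then \eqref{rho} implies \eqref{upper}. Hence $\sr(A)\le n$.

(3) Suppose that $\rc(A)\le n-1$. By simplicity, $\gamma=\inf_\tau d_\tau(h)>0$ for each $h\ne0$. The hypothesis of \eqref{upper} gives
\[
d_\tau(y)\ge n-1+2d_\tau(h)>d_\tau(h)+(n-1+\gamma/2)
\]
for all $\tau$. Hence $h\lesssim y$, and Lemma \ref{Lupper} applies.
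\end{proof}

\begin{rem}
For non-simple unital $A$ with $\rho(A)=0$, Theorem \ref{Tmain} decides between the two values allowed by (1). We have no such criterion for general non-simple $A$ with $1\le\rho(A)<\infty$.
\end{rem}

We now turn to non-simple algebras with strict comparison.

\begin{lem}\label{Lcoker}
Suppose that $A$ has strict comparison and has no non-zero unital quotient whose unit is properly infinite. Let $h,h'\in\Ped(A)_+$ be orthogonal and Cuntz equivalent. For every $x\in M_{2,1}(\wtd A)$ and $\ep>0$, there is a contraction $j\in M_{2,1}(A)$ with $\|x^*j\|\le\ep$ and $\|j^*jh-h\|\le\ep$.
\end{lem}

\begin{proof}
As $\ep$ is arbitrary, we may perturb $x$ and assume that its entries lie in $\mathbb C1+\Ped(A)$. Choose $g\in\Ped(A)_+$ such that $\Her(g)$ contains $h$, $h'$ and the non-scalar parts of the entries of $x$. Put
\[
\varphi=(1-\ep^{-2}xx^*)_+\in M_2(\wtd A),\qquad C=\overline{\varphi M_2(A)\varphi}.
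\]
A contraction $j$ with $jj^*\in C$ satisfies $\|x^*j\|\le\ep$. By (F2), it suffices to find $y\in C_+$ with $h\lesssim y$.

We claim that $C$ is full in $M_2(A)$. Let $M_2(I)$ be the ideal it generates, and suppose that $A/I\ne0$. The image of $\varphi$ annihilates $M_2(A/I)$. If $A/I$ is non-unital, it is essential in its unitization, so the image of $\varphi$ is zero and the image of $xx^*$ is invertible. This is impossible, since the scalar part of $xx^*$ has rank at most one. If $A/I$ has a unit $p$, then the image of $x$, multiplied by $p$, is a right invertible $2\times1$ matrix over $A/I$. So $p$ is properly infinite, which is also excluded. This proves the claim.

Since $g\in\Ped(A)$, there are now $y_1\in C_+$ and $N\ge1$ with $\la g\ra\le N\la y_1\ra$. Put $e=g\oplus g$ and $y=y_1+\varphi^{1/2}e\varphi^{1/2}\in C$. We have $1\le\varphi+\ep^{-2}xx^*$ and $x^*ex\in\Her(g)$. Therefore
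\[
2\la g\ra\le\la e^{1/2}\varphi e^{1/2}\ra+\la e^{1/2}xx^*e^{1/2}\ra\le\la y\ra+\la g\ra .
\]
Iterating gives $(N+1)\la g\ra\le N\la y\ra+\la g\ra\le2N\la y\ra$. Since $2\la h\ra\le\la g\ra$, strict comparison yields $h\lesssim y$.
\end{proof}

\begin{thm}\label{Tpure}
Let $A$ be a pure \CA, or more generally a \CA\ with strict comparison and no one-dimensional quotient. Then
\begin{enumerate}
\item[\rm(1)] $\sr(A)=\infty$ if $A$ has a non-zero unital quotient whose unit is properly infinite;
\item[\rm(2)] $\sr(A)=1$ if $A$ has vanishing index maps and no quotient of $A$ contains a non-zero properly infinite projection;
\item[\rm(3)] $\sr(A)=2$ in all other cases.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) is \cite[Theorem 4.3 and Proposition 6.5]{Rie}. In view of Theorem \ref{Tcomp}, it remains to show that $\sr(A)\le2$ when there is no quotient as in (1).

Suppose not, and let $A_1$, $L$ and $x$ be as in Lemma \ref{Lmin} with $n=2$. Put $D=\wtd A_1$. The algebra $A_1$ satisfies the same hypotheses as $A$. It is noncommutative, so it contains $z\ne0$ with $z^2=0$. For small $\dt$, the elements $h=(z^*z-\dt)_+$ and $h'=(zz^*-\dt)_+$ are non-zero and are as in Lemma \ref{Lcoker}.

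Let $J$ be the ideal generated by $h$. We may assume that $\lambda=1-yx\in L\cap J$ for some row $y$. By Remark \ref{Rau}, choose a row $s$ with entries in $\overline{Dh}$ and $\|ss^*\lambda-\lambda\|<1$. The entries $c_1,\dots,c_N$ of $s^*\lambda$ lie in $L\cap\overline{hD}$. Since $yx+s(s^*\lambda)$ is invertible, so is $x^*x+\sum_{i=1}^Nc_i^*c_i$.

By Lemma \ref{Lcoker}, we can choose $j$ so that $(x+jc_N)^*(x+jc_N)$ is as close as we like to $x^*x+c_N^*c_N$. Replacing $x$ by $x+jc_N\in x+M_{2,1}(L)$ therefore lowers $N$ by one. After $N$ steps we reach a left invertible element of $x+M_{2,1}(L)$, a contradiction.
\end{proof}

\section{Examples}

\begin{exm}
Neither condition in Theorem \ref{Tmain}(2) can be dropped. The Cuntz algebra ${\cal O}_2$ has vanishing index maps and infinite stable rank. If $X$ is the closed unit disc, then $\Cu(C(X))$ is the semigroup of lower semicontinuous functions $X\to\{0,1,\dots,\infty\}$ (\cite{Rob2}). This semigroup has weak cancellation, while $\sr(C(X))=2$. So the upper bound in Theorem \ref{Trho}(1) is attained.
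\end{exm}

\begin{exm}
For each $k\ge1$, Villadsen constructed a unital simple AH algebra ${\cal V}_k$ of stable rank $k+1$ (\cite{Vil}). Its radius of comparison is $k$ (\cite[Section 4]{Chr}). Thus Theorem \ref{Trho}(3) is sharp for every $k$, and Theorem \ref{Trho}(2) gives $\rho({\cal V}_k)=k$.
\end{exm}

\begin{exm}
A separable simple tracially approximately divisible \CA\ has strict comparison (\cite[Theorems 4.11 and 5.2]{FLL}). So Corollary \ref{Cdich} recovers \cite[Corollary 6.5]{FLL}. All ${\cal Z}$-stable \CA s are pure (see \cite{R04}, \cite{Win}), so Theorem \ref{Tpure} extends \cite[Corollary 6.8]{FLL} to a computation of the stable rank without simplicity.
\end{exm}

\begin{exm}
A \CA\ of nuclear dimension $m$ has $m$-comparison (\cite{Robn}), so Theorem \ref{Tcomp} applies to it. If $A$ is separable and has finite decomposition rank, then all its quotients are quasidiagonal (\cite{KW}), hence stably finite. Such an algebra therefore has stable rank one if and only if its index maps vanish.
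\end{exm}

\begin{exm}
Let $A$ be a unital finite simple pure \CA, and let $X$ be a compact metric space. Then $C(X,A)$ is pure (\cite{SV}), and its quotients are the finite algebras $C(Y,A)$ with $Y\subset X$ closed. By Theorem \ref{Tpure}, $\sr(C(X,A))\le2$, whatever the dimension of $X$. The stable rank is one exactly when $K_1(C(X,A))\to K_1(C(Y,A))$ is surjective for every closed $Y$. If $X$ contains an arc and $K_1(A)\ne0$, surjectivity fails when $Y$ consists of the two end points, and so $\sr(C(X,A))=2$.
\end{exm}

\begin{thebibliography}{99}

\bibitem{APRT} R. Antoine, F. Perera, L. Robert and H. Thiel, \emph{$C^*$-algebras of stable rank one and their Cuntz semigroups}, Duke Math. J. 171 (2022), 33--99.

\bibitem{BC} B. Blackadar and J. Cuntz, \emph{The structure of stable algebraically simple $C^*$-algebras}, Amer. J. Math. 104 (1982), 813--822.

\bibitem{BH} B. Blackadar and D. Handelman, \emph{Dimension functions and traces on $C^*$-algebras}, J. Funct. Anal. 45 (1982), 297--340.

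\bibitem{BP} L. G. Brown and G. K. Pedersen, \emph{On the geometry of the unit ball of a $C^*$-algebra}, J. Reine Angew. Math. 469 (1995), 113--147.

\bibitem{Chr} M. S. Christensen, \emph{Regularity of Villadsen algebras and characters on their central sequence algebras}, arXiv:1603.01166.

\bibitem{CRS} A. Ciuperca, L. Robert and L. Santiago, \emph{The Cuntz semigroup of ideals and quotients and a generalized Kasparov stabilization theorem}, J. Operator Theory 64 (2010), 155--169.

\bibitem{CEI} K. T. Coward, G. A. Elliott and C. Ivanescu, \emph{The Cuntz semigroup as an invariant for $C^*$-algebras}, J. Reine Angew. Math. 623 (2008), 161--193.

\bibitem{ERS} G. A. Elliott, L. Robert and L. Santiago, \emph{The cone of lower semicontinuous traces on a $C^*$-algebra}, Amer. J. Math. 133 (2011), 969--1005.

\bibitem{Ex} R. Exel, \emph{A Fredholm operator approach to Morita equivalence}, $K$-Theory 7 (1993), 285--308.

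\bibitem{FLL} X. Fu, K. Li and H. Lin, \emph{Tracial approximate divisibility and stable rank one}, J. London Math. Soc. 106 (2022), 3008--3042.

\bibitem{FL} X. Fu and H. Lin, \emph{Tracial oscillation zero and stable rank one}, arXiv:2112.14007.

\bibitem{HV} R. H. Herman and L. N. Vaserstein, \emph{The stable range of $C^*$-algebras}, Invent. Math. 77 (1984), 553--555.

\bibitem{KW} E. Kirchberg and W. Winter, \emph{Covering dimension and quasidiagonality}, Internat. J. Math. 15 (2004), 63--85.

\bibitem{Lin} H. Lin, \emph{Strict comparison and stable rank one}, arXiv:2301.09250.

\bibitem{OAI} OpenAI, \emph{A counterexample to Kaplansky's quasitrace conjecture and failure of tensor-product stable finiteness}, preprint (2026), github.com/openai/math.

\bibitem{Rie} M. A. Rieffel, \emph{Dimension and stable rank in the $K$-theory of $C^*$-algebras}, Proc. London Math. Soc. 46 (1983), 301--333.

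\bibitem{Robn} L. Robert, \emph{Nuclear dimension and $n$-comparison}, M\"unster J. Math. 4 (2011), 65--71.

\bibitem{Rob2} L. Robert, \emph{The Cuntz semigroup of some spaces of dimension at most two}, C. R. Math. Acad. Sci. Soc. R. Can. 35 (2013), 22--32.

\bibitem{RobZ} L. Robert, \emph{Remarks on ${\cal Z}$-stable projectionless $C^*$-algebras}, Glasgow Math. J. 58 (2016), 273--277.

\bibitem{R92} M. R\o rdam, \emph{On the structure of simple $C^*$-algebras tensored with a UHF-algebra, II}, J. Funct. Anal. 107 (1992), 255--269.

\bibitem{R04} M. R\o rdam, \emph{The stable and the real rank of ${\cal Z}$-absorbing $C^*$-algebras}, Internat. J. Math. 15 (2004), 1065--1084.

\bibitem{RW} M. R\o rdam and W. Winter, \emph{The Jiang--Su algebra revisited}, J. Reine Angew. Math. 642 (2010), 129--155.

\bibitem{SV} A. Seth and E. Vilalta, \emph{Continuous functions over a pure $C^*$-algebra}, arXiv:2602.14809.

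\bibitem{Th20} H. Thiel, \emph{Ranks of operators in simple $C^*$-algebras with stable rank one}, Comm. Math. Phys. 377 (2020), 37--76.

\bibitem{Th26} H. Thiel, \emph{Ranks of operators and pureness of $C^*$-algebras}, arXiv:2610.06761.

\bibitem{Tcanc} A. S. Toms, \emph{Cancellation does not imply stable rank one}, arXiv:math/0509107.

\bibitem{Tflat} A. S. Toms, \emph{Flat dimension growth for $C^*$-algebras}, J. Funct. Anal. 238 (2006), 678--708.

\bibitem{Vil} J. Villadsen, \emph{On the stable rank of simple $C^*$-algebras}, J. Amer. Math. Soc. 12 (1999), 1091--1102.

\bibitem{War} R. B. Warfield, Jr., \emph{Cancellation of modules and groups and stable range of endomorphism rings}, Pacific J. Math. 91 (1980), 457--485.

\bibitem{Win} W. Winter, \emph{Nuclear dimension and ${\cal Z}$-stability of pure $C^*$-algebras}, Invent. Math. 187 (2012), 259--342.

\end{thebibliography}

\end{document}
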